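\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Tightness for Monotone Functionals of Branching Random Walks and Log-Correlated Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider functionals of a log-correlated Gaussian field, or of a time-dependent branching random walk with correlated siblings, that are increasing, $1$-Lipschitz in the supremum norm and invariant under the symmetries of the model. We prove that all of them are tight around their means, with exponential tails, uniformly in the functional and in the size of the system. In particular, every increasing translation invariant event of the Gaussian free field on the two-dimensional torus has a threshold window of bounded width. The key step is a variance inequality for increasing functions, in which the integral over scales in Talagrand's $L^1$--$L^2$ bound is replaced by a supremum.
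\end{abstract}

\section{Introduction}

This paper deals with random fields $X=(X_x)_{x\in V}$, indexed by a finite set $V$, that are sums of contributions from independent random vectors $\xi_1,\dots,\xi_n$. We call these vectors layers and order them from coarse to fine. There are two main examples. In a generalized branching random walk (GBRW), one particle starts at the origin and each particle of generation $k-1$ has $b_k$ children. The displacements of siblings from their parent may be dependent, and their joint law may change with $k$, while different families are independent. Here $\xi_k$ lists the displacements in generation $k$, $V$ is generation $n$, and $X_x$ is the position of $x$. In a log-correlated Gaussian field, such as the Gaussian free field (GFF) on the torus $\Z_N^2$, the layer $\xi_k$ produces the fluctuations of wavelength about $e^{-k}N$, and $n$ is of order $\log N$. In both examples the law of $X$ is preserved by a group $G$ acting transitively on $V$, by tree automorphisms or by translations.

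We call $f:\R^V\to\R$ \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(F1)] It is increasing: $f(\varphi)\le f(\varphi')$ whenever $\varphi\le\varphi'$ coordinatewise.
\item[(F2)] $|f(\varphi)-f(\varphi')|\le\|\varphi-\varphi'\|_\infty$ for all $\varphi,\varphi'$.
\item[(F3)] $f(\varphi\circ g)=f(\varphi)$ for all $g\in G$.
\end{itemize}
The maximum is admissible. So are all order statistics, free energies, values of min-max games on trees, percolation thresholds of level sets, and suitable logarithms of first passage diameters and effective conductances. Our aim is to prove that $f(X)-\E f(X)$ is tight, uniformly in $n$ and over all admissible $f$. The hypotheses on $X$ are given in Section \ref{sec:statement} for Gaussian fields and in Section \ref{sec:nongaussian} for non-Gaussian GBRWs.

Earlier tightness results treat one functional at a time. For the maximum of a branching random walk, see Dekking and Host \cite{DH} (1991) and Addario-Berry and Reed \cite{AR} (2009). Bramson and Zeitouni \cite{BZ} (2009) handled time dependence by means of a Lyapunov function, and Fang \cite{Fa} (2012) extended their method to dependent siblings. Tightness of the maximum of the GFF is due to Bramson and Zeitouni \cite{BZ2} (2012); see also \cite{Ac,Di}. For first passage percolation on log-correlated fields, tightness was proved by geometric multiscale arguments in \cite{DDDF,DG} for the plane, and in \cite{DGZ} for the subcritical phase in any dimension. Biskup, Ding and Goswami \cite{BDG} (2020) obtained subpolynomial bounds on effective resistances; see \cite{ABK} for recent work on diffusion in such media. Crossing heights of the GFF are studied in \cite{FX}, and a min-max game on trees in \cite{ARS}.

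A method that does apply to general functionals is hypercontractivity, in the form of Talagrand's inequality \cite{Ta,CL}. It was applied to Gaussian maxima by Chatterjee \cite{Ch} and Tanguy \cite{Tan}, and to thresholds of increasing events by Rivera \cite{Ri} and Muirhead, Rivera and Vanneuville \cite{MRV}. The closest predecessor of our results is Rivera's variance bound for thresholds of stationary Gaussian fields on a torus. This method does not give tightness here: layer $k$ contributes a term of order $1/k$, and the total is $\log n$. The loss cannot be removed by looking only at the norms of partial derivatives. On the binary tree with independent standard Gaussian displacements $\xi_v$, the partial derivatives of $\sum_{k\le n}\max_{|v|=k}\xi_v$ have the same norms as those of the maximal position, and yet its variance is of order $\log n$.

We remove the loss by combining the two methods. In \cite{BZ,Fa}, a flat stretch in the tail of the maximum is shown to force another flat stretch deeper in the tree, where the tail is smaller. A general $f$ has no recursion for its distribution function. We therefore apply this idea to a different quantity, the variance that remains in the fine layers after the coarse layers have been perturbed.

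Assume that each $\xi_k$ takes values in a Euclidean space and has a smooth positive density. Let $\nabla_k$ be the gradient in $\xi_k$, and let $L_k\ge0$ be the self-adjoint operator of the Dirichlet form $\cE_k(F)=\E|\nabla_kF|^2$. For a standard Gaussian layer, $e^{-tL_k}$ is the Ornstein--Uhlenbeck semigroup. These operators commute, since they act on different variables. Fix a square integrable Lipschitz function $F$ of the layers. By the spectral theorem there is a finite measure $w$ on $[0,\infty)^n$ such that
\[
\E\big[F\,\chi(L_1,\dots,L_n)F\big]=\int\chi(\lambda)\,dw(\lambda)
\]
for all bounded Borel $\chi$. For Gaussian layers, $w$ sorts the squared Hermite coefficients of $F$ by their degree in each layer. For $k>n$ put $L_k=0$, $\cE_k=0$ and $\lambda_k=0$. Define
\[
t_k=\sqrt k-\sqrt{k-1},\qquad T_\ell=\exp\Big(-\frac12\sum_{k\le\ell}t_kL_k\Big),\qquad dw_\ell=\exp\Big(-\sum_{k\le\ell}t_k\lambda_k\Big)dw,
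\]
so that $w_\ell$ is the spectral measure of $T_\ell F$. The sequence $t_k$ decreases, and $1/(2\sqrt k)\le t_k\le1/\sqrt k$. With $A_\ell=\{\lambda:\lambda_k>0\text{ for some }k>\ell\}$, set
\begin{equation}\label{defs}
u(\ell)=w_\ell(A_\ell),\qquad r(\ell)=w_n(A_\ell),\qquad \cE_k^\ell=\cE_k(T_\ell F)=\int\lambda_k\,dw_\ell .
\end{equation}
The kernel of $L_k$ consists of the functions that do not depend on $\xi_k$. Thus $u(\ell)$ is the expected conditional variance of $T_\ell F$ given $\xi_1,\dots,\xi_\ell$. In particular $u(0)=\Var F$, and $u(\ell)=0$ for $\ell\ge n$. The next lemma supplies our recursion bounds. Its second inequality rests on log-convexity in the noise parameter, a device used in \cite{Ch2} to prove disorder chaos.

\begin{lemma}\label{lem:rec}
Let $1\le\ell<m$. Then
\begin{align}
u(\ell-1)-u(\ell)&\ge t_\ell\,\cE_\ell^\ell,\label{rec1}\\
u(m)+r(\ell)&\ge u(\ell)\exp\Big(-\frac{\sqrt m-\sqrt\ell}{u(\ell)}\,\max_{k>\ell}\cE_k^\ell\Big)\quad\text{if }u(\ell)>0,\label{rec2}\\
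\Var F&\le u(\ell)+r(0)+\sqrt\ell\,\max_k\cE_k^0.\label{rec3}
\end{align}
\end{lemma}

\begin{proof}
We have $A_\ell\subset A_{\ell-1}$, and $\lambda_\ell=0$ outside $A_{\ell-1}$. Hence
\[
u(\ell-1)=\int_{A_{\ell-1}}e^{t_\ell\lambda_\ell}\,dw_\ell\ge w_\ell(A_{\ell-1})+t_\ell\int\lambda_\ell\,dw_\ell\ge u(\ell)+t_\ell\,\cE_\ell^\ell,
\]
which is \eqref{rec1}.

The measures $w_m$ and $w_n$ agree outside $A_m$, so $w_m(A_\ell)\le u(m)+r(\ell)$. On the other hand, Jensen's inequality for the normalized restriction of $w_\ell$ to $A_\ell$ gives
\[
w_m(A_\ell)=\int_{A_\ell}\exp\Big(-\sum_{\ell<k\le m}t_k\lambda_k\Big)dw_\ell\ge u(\ell)\exp\Big(-\frac1{u(\ell)}\sum_{\ell<k\le m}t_k\,\cE_k^\ell\Big).
\]
Since $\sum_{\ell<k\le m}t_k=\sqrt m-\sqrt\ell$, this proves \eqref{rec2}.

In the same way $w_\ell(A_0)\le u(\ell)+r(0)$. The bound $1-e^{-y}\le y$ gives $w(A_0)-w_\ell(A_0)\le\sum_{k\le\ell}t_k\cE_k^0$. Adding the two inequalities proves \eqref{rec3}.
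\end{proof}

\section{Assumptions and statement of results for Gaussian fields}\label{sec:statement}

Let $X$ be a nonzero centered Gaussian vector in $\R^V$ whose covariance matrix is $\int_0^SK_s\,ds$, with $S<\infty$. We put $K_s=0$ for $s\ge S$ and make two assumptions on the matrices $K_s$.
\begin{itemize}
\item[(K1)] Each $K_s$ is completely positive, that is, $K_s=qq^{T}$ for some rectangular matrix $q$ with nonnegative entries.
\item[(K2)] $1\ge K_s(x,y)\ge K_{s'}(x,y)$ for all $x,y\in V$ and $0\le s\le s'$.
\end{itemize}
Assumption (K1) says that the field is a nonnegative linear combination of independent Gaussians, scale by scale. Assumption (K2) says that finer scales are less correlated. Below, $C$ and $c$ denote positive constants, which are universal unless stated otherwise. Our first theorem needs no symmetry.

\begin{theorem}\label{thm:var}
Assume (K1) and (K2). Let $f:\R^V\to\R$ be an increasing $C^1$ function with bounded gradient, and set
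\[
D=\E\Big[\Big(\sum_x\partial_xf(X)\Big)^2\Big],\qquad \nu_x=\E\,\partial_xf(X),\qquad I_s=\sum_{x,y}K_s(x,y)\nu_x\nu_y .
\]
Then
\begin{equation}\label{main}
\Var f(X)\le C\,D\,\sup_{s\ge0}\frac{s}{1+\log(D/I_s)},
\end{equation}
where the ratio is taken to be $0$ when $I_s=0$.
\end{theorem}

Note that $I_s\le D$. Talagrand's argument gives \eqref{main} with $\int_0^S(1+\log(D/I_s))^{-1}ds$ in place of the supremum. When $I_s$ decays exponentially, as it does for symmetric functionals of log-correlated fields, the integral is of order $\log S$ and the supremum is bounded.

To state the symmetric case, let $\bar K_s=|V|^{-2}\sum_{x,y}K_s(x,y)$ and
\begin{equation}\label{sigma}
\sigma_X^2=\sup_{s\ge0}\frac{s}{1+\log(1/\bar K_s)} .
\end{equation}

\begin{theorem}\label{thm:tight}
Assume (K1) and (K2), and suppose that the law of $X$ is preserved by a group $G$ acting transitively on $V$. Then every admissible $f$ satisfies
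\[
\PP\big(|f(X)-\E f(X)|\ge y\big)\le4e^{-cy/\sigma_X}\qquad\text{for all }y\ge0 .
\]
\end{theorem}

\begin{corollary}\label{cor:threshold}
Under the assumptions of Theorem \ref{thm:tight}, let $\cA$ be an increasing, $G$-invariant Borel subset of $\R^V$, other than $\emptyset$ and $\R^V$. Then there is $h\in\R$ such that, for all $y\ge0$,
\[
\PP(X+h-y\in\cA)\le4e^{-cy/\sigma_X},\qquad\PP(X+h+y\notin\cA)\le4e^{-cy/\sigma_X}.
\]
\end{corollary}

For independent standard Gaussians, $\sigma_X^2=1/(1+\log|V|)$, and Corollary \ref{cor:threshold} is the Gaussian form of the Friedgut--Kalai theorem \cite{FK}. For Gaussian branching random walks, the quantity $\sigma_X$ gives the exact order of the largest possible fluctuations.

\begin{proposition}\label{prop:sharp}
Let $X$ be a branching random walk with offspring numbers $b_k\ge1$ and independent centered Gaussian displacements, of variance $v_k>0$ in generation $k$. Then
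\[
c\,\sigma_X^2\le\sup_{f\ \mathrm{admissible}}\Var f(X)\le C\sigma_X^2,\qquad\sigma_X^2=\max_{k\le n}\frac{v_1+\dots+v_k}{1+\log(b_1\cdots b_k)} .
\]
\end{proposition}

Our main application is to the torus $V=\Z_N^d$, $N\ge3$, with $G$ the group of translations. Let $\Delta$ be the graph Laplacian. Let $\phi_N$ be the centered Gaussian field whose covariance operator is $(-\Delta)^{-d/2}$ on functions of sum zero and vanishes on constants. This is the GFF for $d=2$ and the membrane model for $d=4$.

\begin{theorem}\label{thm:torus}
For each $d\ge1$ there are constants $C,c>0$, depending only on $d$, such that the following hold for all $N\ge3$ and $y\ge0$.
\begin{itemize}
\item[(a)] Every admissible $f$ satisfies $\PP(|f(\phi_N)-\E f(\phi_N)|\ge y)\le Ce^{-cy}$.
\item[(b)] For every $\cA$ as in Corollary \ref{cor:threshold} there is $h\in\R$ such that $\PP(\phi_N+h-y\in\cA)$ and $\PP(\phi_N+h+y\notin\cA)$ are both at most $Ce^{-cy}$.
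\item[(c)] If $g:\R^V\to\R$ satisfies only (F1) and (F2), and $W\subset V$ has $|W|\ge\delta N^d$, then
\[
\Var\Big(\frac1{|W|}\sum_{z\in W}g\big(\phi_N(\cdot+z)\big)\Big)\le C\big(1+\log(1/\delta)\big).
\]
\end{itemize}
\end{theorem}

Many examples have the following form. Let $\Theta:(0,\infty)^V\to(0,\infty)$ be increasing, translation invariant and homogeneous of degree one. For every $\gamma>0$, the functional $\gamma^{-1}\log\Theta(e^{\gamma\varphi})$ is admissible. By part (a), $\Theta(e^{\gamma\phi_N})$ divided by a deterministic constant is tight in $(0,\infty)$, in every dimension and for every $\gamma$. One may take $\Theta(\omega)$ to be
\begin{itemize}
\item the diameter of the first passage metric with vertex weights $\omega_x$, or the least weight of a non-contractible loop;
\item the least weight of a set of vertices that meets every non-contractible loop;
\item the effective conductance $\min_{p\in\R^V}\sum_x\sum_{i=1}^d\sqrt{\omega_x\omega_{x+e_i}}\,\big(1_{\{i=1\}}+p_{x+e_i}-p_x\big)^2$.
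\end{itemize}
Part (b) applies, for instance, to the event that $\{x:\varphi_x\ge0\}$ has a connected component of at least a given size. Part (c) applies the averaging trick of \cite{BKS} to functionals without symmetry, such as crossing lengths of a rectangle. These results do not locate the mean, and they do not compare rectangles of different shapes.

Theorems \ref{thm:var} and \ref{thm:tight} are proved in Section \ref{sec:proof}, apart from one proposition, whose proof occupies Section \ref{sec:analysis}. Theorem \ref{thm:torus} and Proposition \ref{prop:sharp} are deduced in the appendix.

\section{A Lyapunov function and proofs of Theorems \ref{thm:var} and \ref{thm:tight}}\label{sec:proof}

We return to the general setting of \eqref{defs}. Given $B\ge1$ and $0<a\le1$, consider the following conditions on $F$.
\begin{itemize}
\item[(H1)] $\cE_k^0\le B$ for all $k$.
\item[(H2)] $\cE_\ell^\ell\ge(1-Bt_\ell)\,\cE_k^\ell$ for all $k>\ell\ge1$.
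\item[(H3)] $r(\ell)\le Be^{-a\sqrt\ell}$ for all $\ell\ge0$.
\end{itemize}
Condition (H2) will come from monotonicity, and (H3) from hypercontractivity. Put $\alpha=a/4$ and define the Lyapunov function
\begin{equation}\label{Lyap}
\Phi(\ell)=\log u(\ell)+\psi(\sqrt\ell),\qquad\text{where}\quad\psi(\tau)=\alpha(\tau-\sqrt\tau)
\end{equation}
and $\log0=-\infty$.

\begin{proposition}\label{prop:lyap}
Under (H1)--(H3) there is an integer $\ell_0\ge1$, depending only on $a$ and $B$, such that
\[
\sup_{\ell\ge\ell_0}\Phi(\ell)\le\log(2B/\alpha)+\psi(\sqrt{\ell_0}).
\]
\end{proposition}

We postpone the proof to Section \ref{sec:analysis}. The proposition gives $u(\ell_0)\le2B/\alpha$. Inserting this in \eqref{rec3}, we obtain a bound that does not involve $n$.

\begin{corollary}\label{cor:var}
Under (H1)--(H3), $\Var F\le2B/\alpha+B+B\sqrt{\ell_0}$.
\end{corollary}

We next give a criterion for (H3). A random vector $\xi$ satisfies the logarithmic Sobolev inequality $\mathrm{LS}(\Lambda)$ if $\mathrm{Ent}(h(\xi)^2)\le2\Lambda\,\E|\nabla h(\xi)|^2$ for all smooth $h$. We use the following standard facts \cite[Chapter 5]{BGL}. Standard Gaussian vectors satisfy $\mathrm{LS}(1)$, and $\mathrm{LS}(\Lambda)$ is preserved under independent products. It implies that the associated operator $L$ has spectrum in $\{0\}\cup[1/\Lambda,\infty)$, and that
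\begin{equation}\label{hyper}
\|e^{-tL/2}h\|_2\le\|h\|_{1+e^{-t/\Lambda}}\qquad\text{for all }t\ge0 .
\end{equation}

\begin{lemma}\label{lem:hyp}
Suppose that every layer satisfies $\mathrm{LS}(\Lambda)$, with $\Lambda\ge1$. Let $L=\sum_kL_k$, and let $(h_{k,z})_z$ be the coordinates of $\nabla_kF$. Assume that, for some $B_0$, all $k\le n$ and all $0<t\le1$,
\begin{equation}\label{three}
\cE_k(e^{-tL/2}F)\le B_0\sum_z\|e^{-tL/2}h_{k,z}\|_2^2,\qquad\sum_z\|h_{k,z}\|_2^2\le1,\qquad\sum_z\|h_{k,z}\|_1^2\le e^{2-k/2}.
\end{equation}
Then (H3) holds with $a=1/(24\Lambda)$ and with $B$ depending only on $\Lambda$ and $B_0$.
\end{lemma}

\begin{proof}
On $A_{k-1}\setminus A_k$ we have $\lambda_k>0$ and $\lambda_j=0$ for $j>k$. Hence, $w$-almost everywhere on this set, $\Lambda\lambda_k\ge1$ and $\sum_jt_j\lambda_j\ge t_k\sum_j\lambda_j$. It follows that
\[
w_n(A_{k-1}\setminus A_k)\le\Lambda\int\lambda_k\,e^{-t_k\sum_j\lambda_j}\,dw=\Lambda\,\cE_k(e^{-t_kL/2}F).
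\]
Let $\theta=\tanh(t_k/(2\Lambda))$, so that $1\ge\theta\ge t_k/(3\Lambda)\ge1/(6\Lambda\sqrt k)$. By \eqref{hyper} and H\"older's inequality, $\|e^{-t_kL/2}h\|_2\le\|h\|_1^\theta\|h\|_2^{1-\theta}$. Now use \eqref{three} and H\"older's inequality for the sum over $z$:
\[
w_n(A_{k-1}\setminus A_k)\le\Lambda B_0\Big(\sum_z\|h_{k,z}\|_1^2\Big)^\theta\Big(\sum_z\|h_{k,z}\|_2^2\Big)^{1-\theta}\le\Lambda B_0\,e^2e^{-2a\sqrt k}.
\]
Summing over $k>\ell$ gives $r(\ell)\le\Lambda B_0e^2e^{-a\sqrt\ell}\sum_{k\ge1}e^{-a\sqrt k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
If $D=0$, then $\nabla f(X)=0$ almost surely and $f(X)$ is constant. Assume $D>0$, and let $\sigma>0$ be any number whose square is at least the supremum in \eqref{main}. Then $I_s\le De^{1-s/\sigma^2}$ for all $s$, and we must show that $\Var f(X)\le C\sigma^2D$. Let $n=\lceil S/\sigma^2\rceil$ and
\[
\widehat K_k=\frac1{\sigma^2}\int_{(k-1)\sigma^2}^{k\sigma^2}K_s\,ds,\qquad1\le k\le n .
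\]
The completely positive matrices form a closed convex cone. Indeed, those of trace one are the convex hull of the compact set $\{pp^T:p\ge0,\ |p|=1\}$. Therefore $\widehat K_k=q_kq_k^T$ with $q_k\ge0$ entrywise, and we may take $X=\sigma\sum_kq_k\xi_k$ with independent standard Gaussian vectors $\xi_k$. Put
\[
F=\frac{f(X)}{\sigma\sqrt D},\qquad\mu=\frac{\nabla f(X)}{\sqrt D}.
\]
Then $\nabla_kF=q_k^T\mu$, the coordinates of $\mu$ are nonnegative, and $\E(\sum_x\mu_x)^2=1$.

Since the entries of $\widehat K_k$ are at most one, $\cE_k^0=\E\langle\mu,\widehat K_k\mu\rangle\le1$. This is (H1).

For (H2), recall from Mehler's formula that $\nabla_ke^{-tL_k}=e^{-t}e^{-tL_k}\nabla_k$, and that $\nabla_k$ commutes with $e^{-tL_j}$ for $j\ne k$. Let $\tilde\mu=T_\ell\mu$. Its coordinates are nonnegative because $T_\ell$ is a Markov operator. For $\ell<k\le n$, (K2) gives $\widehat K_\ell\ge\widehat K_k$ entrywise, and so
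\[
\cE_\ell^\ell=e^{-t_\ell}\,\E\langle\tilde\mu,\widehat K_\ell\tilde\mu\rangle\ge(1-t_\ell)\,\E\langle\tilde\mu,\widehat K_k\tilde\mu\rangle=(1-t_\ell)\,\cE_k^\ell .
\]
For $k>n$ there is nothing to prove.

For (H3) we apply Lemma \ref{lem:hyp} with $\Lambda=B_0=1$. The first bound in \eqref{three} follows from the same commutation relations, and the second was proved above. Since $h_{k,z}=(q_k^T\mu)_z\ge0$,
\[
\sum_z\|h_{k,z}\|_1^2=\langle\E\mu,\widehat K_k\,\E\mu\rangle\le\frac{I_{(k-1)\sigma^2}}{D}\le e^{2-k},
\]
which gives the third. Thus (H1)--(H3) hold with universal constants, and Corollary \ref{cor:var} gives $\Var F\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
Let $g$ be an increasing, $G$-invariant $C^1$ function with bounded gradient. By transitivity, $\nu_x=\E\,\partial_xg(X)$ does not depend on $x$. Hence $I_s=(\sum_x\nu_x)^2\bar K_s\le D\bar K_s$, and Theorem \ref{thm:var} yields
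\begin{equation}\label{poincare}
\Var g(X)\le\kappa\,\E\Big[\Big(\sum_x\partial_xg(X)\Big)^2\Big],\qquad\kappa=C\sigma_X^2 .
\end{equation}

We follow the usual route from a Poincar\'e inequality to exponential tails \cite[Section 4.4]{BGL}. Suppose first that $f$ is admissible, smooth and bounded, with $\E f(X)=0$. Then $0\le\sum_x\partial_xf\le1$. For real $\beta$ of either sign, the function $g=\mathrm{sgn}(\beta)e^{\beta f/2}$ is increasing and invariant. With $H(\beta)=\E e^{\beta f(X)}$, \eqref{poincare} gives
\[
H(\beta)-H(\beta/2)^2\le\frac{\kappa\beta^2}4H(\beta).
\]
Iterate this inequality, noting that $H(\beta/2^j)^{2^j}\to1$ as $j\to\infty$. For $|\beta|=\kappa^{-1/2}$ we obtain
\begin{equation}\label{expmom}
H(\beta)\le\prod_{j\ge0}\big(1-4^{-j-1}\big)^{-2^j}\le e^{2/3}<2 .
\end{equation}

For a general admissible $f$, truncate $f$ at $\pm R$ and convolve it with the centered Gaussian density on $\R^V$ with covariance $R^{-1}\mathrm{Id}$. The result $f_R$ is admissible, smooth and bounded, and $f_R(X)\to f(X)$ pointwise and in $L^2$ as $R\to\infty$. By Fatou's lemma, \eqref{expmom} holds for $f-\E f(X)$. Markov's inequality finishes the proof.
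\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Let $f(\varphi)=-\inf\{h:\varphi+h\in\cA\}$. This function is finite, increasing and invariant. It satisfies $f(\varphi+h)=f(\varphi)+h$ for constant $h$, which together with (F1) implies (F2). Take $h=-\E f(X)$. If $X+h-y\in\cA$, then $f(X)\ge\E f(X)+y$. If $X+h+y\notin\cA$, then $f(X)\le\E f(X)-y$. Now apply Theorem \ref{thm:tight}.
\end{proof}

\section{Analysis of the Lyapunov function and proof of Proposition \ref{prop:lyap}}\label{sec:analysis}

We examine $\Phi$ at a point where it is maximal. At such a point $u$ has just decreased slowly. By (H2) and \eqref{rec2}, it must go on decreasing as slowly, up to the error $r$. As $\psi$ is strictly convex, this would produce a larger value of $\Phi$ further on, unless $u$ is already as small as the error.

For $\tau\ge1$ we have
\begin{equation}\label{psi}
\psi(\tau)\ge0,\qquad\psi'(\tau)=\alpha\Big(1-\frac1{2\sqrt\tau}\Big)\in[\alpha/2,\alpha].
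\end{equation}
Choose $\ell_0\ge1$ so large that, for all $\ell\ge\ell_0$,
\begin{equation}\label{l0}
Bt_\ell\le\frac12\qquad\text{and}\qquad\frac\alpha2\,\ell^{1/4}\ge12B+\log2 .
\end{equation}
If $u$ vanishes on $[\ell_0,\infty)$, the proposition is trivial. Otherwise, since $u$ vanishes from $n$ on, the supremum of $\Phi$ over $[\ell_0,\infty)$ is attained at an integer $\ell$ with $u(\ell)>0$. We fix this $\ell$ for the rest of the section and write $\tau=\sqrt\ell$.

\begin{lemma}\label{lem:flat}
If $\ell>\ell_0$, or if $u(\ell)\ge2B/\alpha$, then
\begin{equation}\label{flat}
\max_{k>\ell}\cE_k^\ell\le\Big(\psi'(\tau)+\frac{4B}\tau\Big)u(\ell).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:small}
If \eqref{flat} holds, then $\Phi(\ell)\le\log B$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:lyap}]
By the two lemmas, either $\Phi(\ell)\le\log B$, or else $\ell=\ell_0$ and $u(\ell_0)<2B/\alpha$. In both cases $\Phi(\ell)\le\log(2B/\alpha)+\psi(\sqrt{\ell_0})$.
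\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
If $u(\ell)\ge2B/\alpha$, then (H1) and \eqref{psi} give $\cE_k^\ell\le\cE_k^0\le B\le\psi'(\tau)u(\ell)$ for every $k$.

Suppose now that $\ell>\ell_0$. Then $\Phi(\ell-1)\le\Phi(\ell)$. By convexity, $\psi(\sqrt\ell)-\psi(\sqrt{\ell-1})\le\psi'(\tau)t_\ell$, and so $u(\ell-1)\le u(\ell)e^{\psi'(\tau)t_\ell}$. Combine this with \eqref{rec1} and the bound $e^y-1\le y(1+y)$, valid for $0\le y\le1$. We get
\[
\cE_\ell^\ell\le(1+t_\ell)\,\psi'(\tau)\,u(\ell).
\]
By (H2) and \eqref{l0}, every $k>\ell$ satisfies
\[
\cE_k^\ell\le\frac{1+t_\ell}{1-Bt_\ell}\,\psi'(\tau)\,u(\ell)\le(1+4Bt_\ell)\,\psi'(\tau)\,u(\ell).
\]
Since $\psi'(\tau)\le1$ and $t_\ell\le1/\tau$, \eqref{flat} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Take $m=16\ell$, so that $\sqrt m-\sqrt\ell=3\tau$. Let
\[
\eta=\psi(4\tau)-\psi(\tau)=\alpha(3\tau-\sqrt\tau).
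\]
By \eqref{psi} and \eqref{l0},
\[
3\tau\Big(\psi'(\tau)+\frac{4B}\tau\Big)=\eta-\frac\alpha2\sqrt\tau+12B\le\eta-\log2 .
\]
Therefore \eqref{rec2} and \eqref{flat} give $u(m)+r(\ell)\ge2e^{-\eta}u(\ell)$. On the other hand, $\Phi(m)\le\Phi(\ell)$ means that $u(m)\le e^{-\eta}u(\ell)$. Subtracting, we find $u(\ell)\le e^\eta r(\ell)$. By (H3) and the choice $\alpha=a/4$,
\[
\Phi(\ell)\le\psi(4\tau)+\log r(\ell)\le4\alpha\tau+\log B-a\tau=\log B.\qedhere
\]
\end{proof}

\section{Tightness for non-Gaussian displacements}\label{sec:nongaussian}

Proposition \ref{prop:lyap} does not use the Gaussian law. We now apply it to GBRWs, with $G$ the automorphism group of the genealogical tree. We assume that there are constants $b$ and $\Lambda\ge1$ such that the following hold for all $k$.
\begin{itemize}
\item[(B)] $2\le b_k\le b$.
\item[(G1)] The displacement vector of a family in generation $k$ has a density $e^{-U_k}$ on $\R^{b_k}$. The function $U_k$ is smooth and invariant under permutations of the coordinates, and its Hessian has operator norm at most $\Lambda$.
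\item[(G2)] This vector satisfies $\mathrm{LS}(\Lambda)$.
\end{itemize}
Siblings may be positively or negatively correlated, and no regularity in $k$ is required. For example, one may take uniformly bounded exchangeable vectors, with arbitrary dependence, and add independent Gaussian noise of a fixed positive variance to each coordinate; see \cite{BGMZ} for (G2) in this case.

\begin{theorem}\label{thm:gbrw}
Assume (B), (G1) and (G2). There is $c>0$, depending only on $b$ and $\Lambda$, such that for every $n$, every admissible $f$ and every $y\ge0$,
\[
\PP\big(|f(X)-\E f(X)|\ge y\big)\le4e^{-cy}.
\]
\end{theorem}

This covers, for instance, the $j$-th largest position, uniformly in $j$. It also covers the value of the game obtained by prescribing a maximum, a minimum or an average in each generation, in any order.

\begin{proof}
It suffices to prove \eqref{poincare} with $\kappa$ depending only on $b$ and $\Lambda$, since the rest of the proof of Theorem \ref{thm:tight} then applies unchanged. Let $g$ be as in \eqref{poincare}. By scaling, we may assume that $\E(\sum_x\partial_xg(X))^2=1$; if this expectation is zero, $g(X)$ is constant. Put $F=g(X)$. For a particle $v$ of generation $|v|\ge1$, the derivative of $F$ in the displacement of $v$ is
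\[
h_v=\sum_{x\in V:\ x\text{ equals or descends from }v}\partial_xg(X)\ge0 .
\]
For each $k$ we have $\sum_{|v|=k}h_v=\sum_x\partial_xg(X)$, and by symmetry $\E h_v$ depends only on $|v|$. Hence
\begin{equation}\label{treenorms}
\sum_{|v|=k}\|h_v\|_2^2\le1,\qquad\sum_{|v|=k}\|h_v\|_1^2\le(b_1\cdots b_k)^{-1}\le2^{-k}.
\end{equation}
This gives (H1) and the last two bounds in \eqref{three}.

Consider an operator $T=\prod_je^{-s_jL_j}$ with $0\le s_j\le1/2$. It acts by running the diffusion $dZ=-\nabla U_j(Z)\,dt+\sqrt2\,d\mathbf W$ for time $s_j$ on the displacement vector of each family of generation $j$, with independent Brownian motions $\mathbf W$. Fix a family of generation $k$, and let $\mathbf h$ be the vector of the $h_v$ over its members. The Jacobian $J$ of its flow solves $\dot J=-\mathrm{Hess}\,U_k(Z)J$ with $J_0=\mathrm{Id}$, so $\|J_{s_k}-\mathrm{Id}\|\le e^{\Lambda s_k}-1$. The gradient $\nabla TF$ in the coordinates of this family is the expectation of $J_{s_k}^T\mathbf h$, with $\mathbf h$ evaluated at the evolved configuration. Since $\mathbf h\ge0$, we have $T|\mathbf h|\le\sum_vTh_v\le\sqrt b\,|T\mathbf h|$, the sum being over the family. Therefore
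\[
|\nabla TF-T\mathbf h|\le\epsilon_k|T\mathbf h|,\qquad\epsilon_k=\sqrt b\,(e^{\Lambda s_k}-1).
\]
Summing over the families of generation $k$, we obtain
\begin{equation}\label{commute}
(1-2\epsilon_k)\,Q_k\le\cE_k(TF)\le(1+\epsilon_k)^2Q_k,\qquad Q_k=\sum_{|v|=k}\|Th_v\|_2^2 .
\end{equation}

With all $s_j=t/2$, the upper bound in \eqref{commute} is the first bound in \eqref{three}. So (H3) follows from (G2) and Lemma \ref{lem:hyp}.

Finally take $T=T_\ell$. The function $Th_v$ is the sum of the nonnegative functions $Th_{v'}$ over the children $v'$ of $v$. Thus $Q_k$ is nonincreasing in $k$. For $\ell<k\le n$ we have $\epsilon_k=0$, so $\cE_k^\ell=Q_k\le Q_\ell$. Also $2\epsilon_\ell\le Bt_\ell$ for some $B=B(b,\Lambda)$. The lower bound in \eqref{commute} now gives (H2) when $Bt_\ell\le1$, and (H2) is trivial otherwise. Corollary \ref{cor:var} completes the proof.
\end{proof}

For the maximum alone, the results of \cite{Fa} allow random offspring numbers and displacement laws with atoms or exponential tails, which Theorem \ref{thm:gbrw} does not. We do not know whether Theorems \ref{thm:tight} and \ref{thm:gbrw} remain true without the monotonicity assumption (F1).

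\section*{Appendix}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Constants in this proof depend on $d$. Let $p_t=e^{t\Delta}$ be the heat kernel. The eigenvalues of $-\Delta$ are $\zeta_j=4\sum_i\sin^2(\pi j_i/N)$, for $j\in\Z^d\cap(-N/2,N/2]^d$, and $16|j|^2\le N^2\zeta_j\le4\pi^2|j|^2$. Since $p_t(0,0)=N^{-d}\sum_je^{-t\zeta_j}$, it follows that
\begin{equation}\label{heat}
c(1+t)^{-d/2}\le p_t(0,0)\le C(1+t)^{-d/2}\qquad\text{for }0\le t\le N^2 .
\end{equation}
Write $dm(t)=\Gamma(d/2)^{-1}t^{d/2-1}dt$. The covariance of $\phi_N$ is $\int_0^\infty(p_t-N^{-d})\,dm(t)$. We first treat the centered Gaussian field $X$ with covariance $\int_0^{N^2}p_t\,dm(t)$.

Let $s(t)=\int_t^{N^2}p_{t'}(0,0)\,dm(t')$ and $S=s(0)$, and define $K_{s(t)}=p_t/p_t(0,0)$ for $0<t\le N^2$. Then the covariance of $X$ is $\int_0^SK_s\,ds$. Assumption (K1) holds because $p_t=p_{t/2}p_{t/2}^T$. The entries of $K_s$ are at most one because $p_t$ is positive semidefinite with constant diagonal. Price's theorem \cite{Pr} states that, on every finite Abelian Cayley graph, $p_t(x,y)/p_t(x,x)$ is nondecreasing in $t$. This gives (K2). By \eqref{heat},
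\[
s(t)\le C\Big(1+\log\frac{1+N^2}{1+t}\Big),\qquad\frac1{\bar K_{s(t)}}=N^dp_t(0,0)\ge\max\Big\{1,\ c\Big(\frac{1+N^2}{1+t}\Big)^{d/2}\Big\}.
\]
Hence $\sigma_X^2\le C$, and Theorem \ref{thm:tight} proves (a) for $X$.

For (c), we may assume by approximation that $g$ is smooth. Let $f$ be the average of its translates by $W$. Then $D\le1$, and stationarity gives $\nu_x\le|W|^{-1}\sum_y\nu_y\le\sqrt D/|W|$. Thus $I_s\le D\min\{1,\bar K_s/\delta^2\}$, and so
\[
1+\log(D/I_s)\ge\frac{1+\log(1/\bar K_s)}{1+2\log(1/\delta)} .
\]
Theorem \ref{thm:var} now proves (c) for $X$.

It remains to pass from $X$ to $\phi_N$. Let $Z$ be a constant centered Gaussian field of variance $N^{-d}m([0,N^2])=1/\Gamma(d/2+1)$, independent of $\phi_N$. Let $Y$ be a centered Gaussian field with covariance $\int_{N^2}^\infty(p_t-N^{-d})\,dm(t)$, independent of $X$. The fields $\phi_N+Z$ and $X+Y$ have the same law, so we may couple them to be equal. With independent standard Gaussians $\gamma_j,\gamma_j'$, the field $Y$ has the law of
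\[
\sum_{j\ne0}a_j\Big(\gamma_j\cos\frac{2\pi j\cdot x}N+\gamma_j'\sin\frac{2\pi j\cdot x}N\Big),\qquad a_j^2=\int_1^\infty e^{-N^2\zeta_jt}\,dm(t)\le Ce^{-|j|^2}.
\]
Since $\sum_ja_j\le C$, the variable $\|\phi_N-X\|_\infty\le|Z|+\|Y\|_\infty$ satisfies $\E e^{\|\phi_N-X\|_\infty}\le C$. By (F2), statements (a) and (c) carry over to $\phi_N$. Statement (b) follows from (a) as in the proof of Corollary \ref{cor:threshold}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Put $s_k=v_1+\dots+v_k$ and $N_k=b_1\cdots b_k$. For $s_{k-1}\le s<s_k$, let $K_s(x,y)$ be the indicator that $x$ and $y$ have the same ancestor in generation $k$. These matrices decompose the covariance of $X$ and satisfy (K1) and (K2), and $\bar K_s=1/N_k$. This gives the formula for $\sigma_X^2$, and Theorem \ref{thm:tight} gives the upper bound.

For the lower bound, fix $k$. For each particle of generation $k$, average the positions of its descendants in $V$, and let $f$ be the largest of these averages. Then $f$ is admissible, and $f(X)$ is the maximum of $N_k$ jointly Gaussian centered variables with variances at least $s_k$. Nazarov's inequality \cite{CCK} implies that such a maximum has a density bounded by $M=(\sqrt{2\log N_k}+2)/\sqrt{s_k}$. A random variable with density at most $M$ has variance at least $1/(12M^2)$. Therefore $\Var f(X)\ge s_k/(72(1+\log N_k))$.
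\end{proof}

\end{document}
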